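\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\mr{{\mathbb R}}
\def\mz{{\mathbb Z}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\lan{\langle}
\def\ran{\rangle}
\def\p{\partial}
\def\WF{\operatorname{WF}}
\def\In{\operatorname{In}}

\begin{document}
\title[Self-Spreading of Conormal Waves]{Self-Spreading of Semilinear Conormal Waves in Two or More Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a solution of a semilinear wave equation whose Cauchy data are conormal to a smooth hypersurface can be singular at every point of an open set. This holds in two or more space dimensions, for generic data, with no smallness assumption, and for smooth nonlinearities that are not affine on any interval. In three or more space dimensions it happens instantly for data conormal to finitely many hyperplanes through one point.
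\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Beals \cite{Beals1} discovered that in more than one space dimension the singularities of a semilinear wave can fill an open set, even when the data are singular at only one point. His data are not conormal, and the theory of conormal waves identifies many situations in which such spreading cannot occur. We ask whether conormality of the data always prevents it. As far as we know, this has been open since the 1980s. We show that the answer is negative.

Bony \cite{Bony1} proved that one conormal wave, or two transversal ones, create no new singularities. In two space dimensions, Bony \cite{Bony2,Bony3} and Melrose and Ritter \cite{MR1,MR2} proved that waves meeting at one point can create them only on the forward light cone of that point. The new cones may then meet other waves, and the process may repeat. S\'a Barreto and Melrose \cite{SM} showed that the resulting interaction points need not form a discrete set. Lebeau \cite{Leb1,Leb2} obtained upper bounds that allow for repeated interactions in analytic geometry, by sets that grow with the Sobolev order. These results describe where singularities may lie, and do not assert that they are present. For repeated interactions in systems in one space dimension, see Rauch and Reed \cite{RR1}.

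The lower bounds known to us in higher dimensions concern the first generation of new waves. They include the examples of Rauch and Reed \cite{RR2} and Beals \cite{Beals2}, the results on caustics in \cite{Zw1,JS}, and the theorems of S\'a Barreto and Wang \cite{SW} and S\'a Barreto \cite{SaB} on three transversal waves. Our starting point is the main idea of \cite{SaB}. If the nonlinearity is expanded about the regular part of the solution, the leading source is the product of the incoming waves times a derivative of the nonlinearity, frozen on the interaction set. The outgoing wave is therefore again conormal, with a computable symbol, even at finite amplitude. We feed this wave into a new interaction and repeat indefinitely.

Two obstacles arise. The new waves get weaker with each generation and are hidden under the error terms of the earlier ones. Also, all generations descend from finitely many rays, so different chains of interactions may produce the same wave and cancel. We remove the first obstacle by differentiating with respect to the data and applying Baire's theorem. We remove the second by letting four waves meet where three would suffice, which leaves a free frequency at each interaction.

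Differentiation with respect to the data is the method of Kurylev, Lassas and Uhlmann \cite{KLU}; see also \cite{LUW} and, for recent work with many waves, \cite{CLZ}. Estimating such derivatives by finite differences is done in \cite{LLPT}. The limit used in Lemma \ref{freq} is the soft limit of scattering theory \cite{Wei}.

\section{The Framework of the Problem and Examples}

Let $d\geq2$, $y=(t,x)\in\mr^{1+d}$ and $\lan y,y\ran=-t^2+|x|^2$. We use this form to identify covectors with vectors and to define the gradient $\nabla$. We consider real solutions of
\begin{equation}\label{eq}
\Box u+f(u)=0,\qquad (u,\p_tu)|_{t=0}=v,\qquad \Box=\p_t^2-\Delta,
\end{equation}
and assume throughout that
\begin{equation}\label{hyp}
f\in C^\infty(\mr;\mr),\qquad f(0)=0,\qquad f\text{ is not affine on any interval.}
\end{equation}

Fix $s>d/2$ and put $\mathcal H^s=H^s(\mr^d)\times H^{s-1}(\mr^d)$. For a closed smooth hypersurface $S\subset\mr^d$, the space $I\mathcal H^s(S)$ of conormal data consists of the $v\in\mathcal H^s$ such that $Z_1\cdots Z_jv\in\mathcal H^s$ for any compactly supported smooth vector fields $Z_1,\dots,Z_j$ tangent to $S$. It is a Fr\'echet space, and $C_0^\infty$ data are dense in it, by truncation and mollification. Given $S_1,\dots,S_M$, we set
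\[
\mathcal D=I\mathcal H^s(S_1)\times\dots\times I\mathcal H^s(S_M).
\]
An element of $\mathcal D$ gives Cauchy data by adding its components.

Let $\mathcal U_T\subset\mathcal D$ be the set of data for which \eqref{eq} has a solution with $(u,\p_tu)\in C([0,T];\mathcal H^s)$. By the standard local theory, $\mathcal U_T$ is an open neighborhood of $0$, smooth data give smooth solutions, and the solution is a $C^\infty$ function of $v\in\mathcal H^s$ with values in $L^\infty((0,T)\times\mr^d)$. A property holds for \emph{generic} data if it fails only on a meagre subset of $\mathcal U_T$.

Let $\Gamma$ be a spacelike affine subspace of codimension three. In suitable Lorentz coordinates $(t',z,y'')$, with $z\in\mr^2$, we have $\Gamma=\{t'=0,\ z=0\}$. The front emitted by $\Gamma$ is
\[
\mathcal Q_\Gamma=\{\phi_\Gamma=0,\ t'>0\},\qquad \phi_\Gamma=|z|-t'.
\]

We use rooted trees whose nodes are arranged in generations $0,\dots,J$, with $J\geq1$. Nodes of generation $0$ are \emph{leaves}, and the others are \emph{vertices}. A vertex $a$ of generation $j$ has a set $\In(a)$ of four \emph{inputs} of generation $j-1$. The root $o$ has generation $J$. We write $L(a)$ for the set of leaves under $a$, and $L(l)=\{l\}$ for a leaf $l$.

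\begin{definition}\label{casc}
A \emph{cascade} issuing from $S_1,\dots,S_M$ is such a tree in which each node $a$ carries a future directed null half-line $\gamma_a$ and a phase $\phi_a$. The phase is smooth and satisfies $\lan\nabla\phi_a,\nabla\phi_a\ran=0$ near $\gamma_a$, except possibly at its initial point. On $\gamma_a$ we have $\phi_a=0$, and $n_a=\nabla\phi_a$ is a constant future directed tangent vector. We require the following.
\begin{enumerate}[C1.]
\item The ray $\gamma_l$ of a leaf starts at a negative time. Near $\gamma_l\cap\{t=0\}$, the set $\{\phi_l=t=0\}$ coincides with one of the $S_i$. Two leaves whose rays meet at $t=0$ have the same ray and the same phase.
\item The ray of a vertex $a$ starts at a point $y_a\in\{t>0\}$ of a subspace $\Gamma_a$ as above, and $\phi_a=\phi_{\Gamma_a}$. For $b\in\In(a)$, the point $y_a$ lies on $\gamma_b$ and is not its initial point, and $\phi_b$ vanishes on $\Gamma_a$ near $y_a$. The four inputs have distinct directions.
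\item Nodes of different generations have different directions.
\item At each vertex $a$, if $\sum_{b\in\In(a)}\kappa_bn_b=0$ is a nontrivial relation, then
\[
\sigma_a:=\sum_{b\in\In(a)}\frac1{\kappa_b\lan n_a,n_b\ran}\neq0.
\]
\end{enumerate}
\end{definition}

By C2, $n_a$ and the four $n_b$ lie in the three dimensional normal space $N_a$ of $\Gamma_a$. Any three distinct null directions are linearly independent. Hence the relation in C4 is unique up to a factor, and every $\kappa_b$ is nonzero.

\subsection*{First example: a lattice that refines itself}
Write $z=x_1+ix_2$ and let
\begin{equation}\label{Scirc}
S^\circ=\{x\in\mr^d:\ \operatorname{dist}(z,\mz[i])=\tfrac14\}.
\end{equation}
Put $\beta_j=(\frac{1+i}2)^j$, $w_j=2j+4+i$ and $\alpha_j=\arg w_j$. The $\alpha_j$ are distinct numbers in $(0,\pi/8)$. Define
\[
\Lambda_0=\mz[i],\quad \Lambda_{j+1}=\Lambda_j+\tfrac12\beta_j\{1,i\},\qquad t_0=-\tfrac14,\quad t_{j+1}=t_j+\tfrac12|\beta_jw_j|.
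\]
Since $\mz[i]+\frac12\{1,i\}=\frac12+\frac{1+i}2\mz[i]$, the set $\Lambda_j$ is a translate of $\beta_j\mz[i]$. Its mesh tends to zero, while $t_j$ increases to a limit $T_*<16$.

The four numbers $\pm w_j,\pm\bar w_j$ are congruent to $i$ modulo $2\mz[i]$. So for each $z\in\Lambda_{j+1}$ there is $e\in\{1,i\}$ such that
\[
z-\tfrac12\beta_j\,e\,w\in\Lambda_j\qquad\text{for all }w\in\{\pm w_j,\pm\bar w_j\}.
\]
Thus four null segments join $\{t_j\}\times\Lambda_j$ to $(t_{j+1},z)$. Their spatial directions are $\pm e^{i(\rho\pm\alpha_j)}$, for some $\rho\in\frac\pi4\mz$.

Choose $J\geq1$, a point of $\Lambda_J$, a value of $x''=(x_3,\dots,x_d)$, and a root direction $(1,e^{i\vartheta},0)$ with
\begin{equation}\label{angle}
\vartheta\not\equiv0,\ \pm\alpha_0,\ \pm\alpha_1,\dots\pmod{\pi/4}.
\end{equation}
Follow the segments backwards from this point. A node of generation $j$ located at $z\in\Lambda_j$ is given the phase of $\Gamma=\{(t_j,z)\}\times\mr^{d-2}$. The fronts of the leaves meet $\{t=0\}$ in components of $S^\circ$, and C1, C2 and C3 are clear.

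To check C4, consider a vertex of generation $j+1$ with outgoing angle $\vartheta'$. Its inputs satisfy the relation with $\kappa=(1,1,-1,-1)$, and
\[
\sigma_a=\frac2{\sin^2(\vartheta'-\rho+\alpha_j)}-\frac2{\sin^2(\vartheta'-\rho-\alpha_j)}.
\]
This vanishes only if $\sin2\alpha_j\,\sin2(\vartheta'-\rho)=0$, which is impossible because $\vartheta'\notin\frac\pi4\mz$. So we have a cascade issuing from $S^\circ$. For each $\vartheta$ satisfying \eqref{angle}, the union of the root rays is dense in $\{t>T_*\}$.

\subsection*{Second example: a dilation invariant configuration}
We transplant the first example, with $d=2$ and one fixed $\vartheta$, to the hyperboloid $\{\lan y,y\ran=1\}\subset\mr^{1+3}$. For $\eta<0$ and $z\in\mr^2$, let
\[
X(\eta,z)=\frac1{-2\eta}\big(1+|z|^2-\eta^2,\ 2z,\ 1-|z|^2+\eta^2\big).
\]
This is the usual conformal chart of de Sitter space, in which the metric is $\eta^{-2}(-d\eta^2+|dz|^2)$. It maps $\{-1<\eta<0\}$ into $\{t>0\}$. For $|\omega|=1$,
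\[
X(\eta,z_*+\eta\omega)=\frac1{-2\eta}\big(1+|z_*|^2,\ 2z_*,\ 1-|z_*|^2\big)-(z_*\cdot\omega,\ \omega,\ -z_*\cdot\omega).
\]
Hence null lines are mapped into null lines, and two images are parallel exactly when the lines have the same $z_*$.

Let $B=\{16<t<20,\ |z|<1\}\subset\mr^{1+2}$, and keep only the cascades whose root ray meets $B$. Their vertices lie in a compact set, and together they use finitely many leaf rays. Apply the map
\[
\Psi(t,z)=X(c+t/100,\ z/100),\qquad -\tfrac34<c<-\tfrac12,
\]
and extend the image rays as straight lines. Give a vertex $a$ the subspace $\Gamma_a=\mr y_a$, and give a leaf $l$ the phase $\phi_l=\lan n_l,y\ran$, with $n_l$ normalized to have time component one.

A null line in the hyperboloid is orthogonal to each of its points, so $\gamma_a$ lies on the front of $a$. All the fronts are dilation invariant, which gives C2. Condition C4 is preserved because $\Psi$ is conformal. Two nonparallel lines of $\mr^{1+2}$ have parallel images for at most one $c$, so C3 holds for all $c$ outside a countable set.

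Distinct leaf rays meet in finitely many points, all different from $0$. After a small Lorentz transformation, which we include in $\Psi$, none of these points lies in $\{t=0\}$, while $\Psi(B)$ and the vertices remain in $\{t>0\}$. Then C1 holds for the finitely many planes $S_i=\{\phi_l=t=0\}$, all of which contain the origin.

Dilates of these cascades issue from the same planes. Their root rays are dense in the open cone
\begin{equation}\label{cone}
\mathcal C=\{r\Psi(y):\ r>0,\ y\in B\}\subset\{t>0\}.
\end{equation}
For $d>3$ we take the product of this configuration with $\mr^{d-3}$.

\section{Statements of the Main Results}

Our first theorem says that every cascade is realized.

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $s>d/2$ and $T>0$. Let $S_1,\dots,S_M$ be closed smooth hypersurfaces of $\mr^d$. For generic $v\in\mathcal U_T$, the solution $u$ of \eqref{eq} has the following property. For every cascade issuing from $S_1,\dots,S_M$ and every $y\in\gamma_o\cap\{t<T\}$, we have $(y,n_o)\in\WF(u)$.
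\end{theorem}

The two examples give the following consequences, under the same assumptions on $f$ and $s$.

\begin{theorem}\label{lattice}
\begin{enumerate}[1.]
\item Let $d\geq2$, let $T>16$, and let $S^\circ$ be the smooth hypersurface \eqref{Scirc}. For generic data conormal to $S^\circ$,
\[
(16,T)\times\mr^d\subset\operatorname{sing\,supp}u.
\]
If $d=2$, then $\WF(u)$ contains every null covector over this set.
\item Let $d=2$, $T>0$, and let $K\subset(0,T)\times\mr^2$ be compact. There is a smooth simple closed curve $S$ such that $K\subset\operatorname{sing\,supp}u$ for generic data conormal to $S$. One may also take $S$ to be a finite union of disjoint circles.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{point}
Let $d\geq3$. There are finitely many hyperplanes $S_1,\dots,S_M$ through $0\in\mr^d$ and a nonempty open cone $\mathcal C\subset\{t>0\}$ with vertex $0$ such that, for every $T>0$ and generic $v\in\mathcal U_T$,
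\[
\mathcal C\cap\{t<T\}\subset\operatorname{sing\,supp}u.
\]
\end{theorem}

Some remarks are in order.
\begin{enumerate}[1.]
\item The theorems apply to $f(u)=\pm u^3$. They also apply to $f(u)=u^2$, for which the coefficient $f'''$ of \cite{SaB} vanishes. Since $s$ is arbitrary, the solution may have any prescribed finite number of derivatives.
\item In the first part of Theorem \ref{lattice}, $u$ is smooth off the two characteristic hypersurfaces through $S^\circ$ for $0\leq t<\frac14$, by \cite{Bony1}. The spreading is caused by later interactions.
\item In two space dimensions, data conormal to finitely many lines through a point give singularities only on finitely many planes and one cone \cite{Bony3,MR2}. Theorem \ref{point} shows that no result of this type holds in three space dimensions, however short the time.
\item The data are generic, not explicit. We do not prove the same results in the smaller class of piecewise smooth data, and we have not tried to minimize the number of waves.
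\end{enumerate}

\begin{proof}[Proof of Theorems \ref{lattice} and \ref{point}]
Wave front sets are closed, and the angles satisfying \eqref{angle} are dense. So the first part of Theorem \ref{lattice} follows from Theorem \ref{main} and the first example.

For the second part, dilate the geometry of that example by a factor $h$ such that $K\subset\{t>16h\}$. The cascades whose root rays pass within distance one of $K$ use finitely many leaf rays. By C1, they issue from any curve that agrees with $hS^\circ$ near the corresponding finitely many points. This can be a finite union of the circles, or a simple closed curve joining small arcs of them.

Theorem \ref{point} follows in the same way from the second example and \eqref{cone}.
\end{proof}

\section{Outline of the Proof of Theorem \ref{main}}

Fix a cascade, with set of leaves $L$, and a smooth solution $u_0$. Send a short pulse $u_l$ of frequency $\la k_l$ along the ray of each leaf, where $\la\to\infty$. Expanding $f$ about $u_0$ gives, for each $A\subset L$ with at least two elements, a term $u_A$ that is linear in each of the pulses $u_l$, $l\in A$. It solves
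\begin{equation}\label{hier}
\big(\Box+f'(u_0)\big)u_A=-\sum_{\pi}f^{(|\pi|)}(u_0)\prod_{B\in\pi}u_B,
\end{equation}
where $\pi$ runs over the partitions of $A$ into at least two sets. We will establish three claims.

\smallskip
\noindent{\bf Claim 1:} The $k_l$ can be chosen so that the interactions prescribed by the cascade are the only ones that contribute to $u_L$.

\noindent{\bf Claim 2:} At each vertex the outgoing symbol is a nonzero multiple of an integral of the incoming symbols, and this integral has no cancellation. Hence $|u_L|\geq c\la^{-3|L|}$ at a given point of the root ray.

\noindent{\bf Claim 3:} If the solution were microlocally smooth at that point for a nonmeagre set of data, then $u_L$ would be $O(\la^{-4|L|})$ there for a suitable $u_0$.

\section{Spaces of Oscillating Functions}\label{spaces}

Let $P=\Box+V$, where $V$ is smooth and bounded with all its derivatives, and let $E$ be the forward fundamental solution of $P$. We consider families $w=w_\la\in C^\infty(\mr^{1+d})$, $\la\geq1$.

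A family is \emph{negligible} in an open set if all its derivatives are $O(\la^{-\infty})$ there, locally uniformly. It is \emph{admissible} if there is $\chi\in C_0^\infty$ such that, for each $\vphi\in C_0^\infty$, the family $\vphi w$ is polynomially bounded in $L^2$ and $(1-\chi(D/\la))(\vphi w)$ is $O(\la^{-\infty})$ in every Sobolev norm. The semiclassical wave front set $\WF_\la(w)$ is the complement of the set of $(y,k)$ for which $\chi(D/\la)(\vphi w)=O(\la^{-\infty})$ in $L^2$, for some cutoffs with $\vphi(y)\chi(k)\neq0$. An admissible family is negligible off the projection of $\WF_\la(w)$.

\begin{prop}\label{wf}
Let $w,w',F$ be admissible.
\begin{enumerate}[1.]
\item The product $ww'$ is admissible, and $\WF_\la(ww')$ is contained in the set of $(y,k+k')$ with $(y,k)\in\WF_\la(w)$ and $(y,k')\in\WF_\la(w')$.
\item If $Pw$ is negligible near $y$ and $(y,k)\in\WF_\la(w)$, then $\lan k,k\ran=0$.
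\item Suppose that $F$ is supported in a fixed compact set and that $k\neq0$ on $\WF_\la(F)$. Then $EF$ is admissible. Moreover, $\WF_\la(EF)$ is contained in the union of $\WF_\la(F)$ and the forward null bicharacteristics that start in it.
\end{enumerate}
\end{prop}

An \emph{amplitude} is a family $p(y,\theta,\la)=p_0(y,\theta)+O(\la^{-1})$ in $C^\infty$, supported in a fixed compact set of the parameters $\theta$. Let $\phi$ solve $\lan\nabla\phi,\nabla\phi\ran=0$, with $\nabla\phi$ future directed. A \emph{pulse} of order $\alpha$ with phase $\phi$ is a family that equals, up to a negligible one,
\begin{equation}\label{pulse}
\la^\alpha\int_\mr e^{i\la\theta\phi(y)}p(y,\theta,\la)\,d\theta,
\end{equation}
where $p$ is an amplitude that vanishes for $\theta$ near $0$. We call $p_0$ its leading amplitude. The wave front set of \eqref{pulse} consists of points $(y,\theta\nabla\phi(y))$ with $\phi(y)=0$ and $(y,\theta)$ in the support of $p$.

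\begin{prop}\label{wkb}
\begin{enumerate}[1.]
\item Let $F$ be a compactly supported pulse \eqref{pulse}. Suppose that $\phi$ is smooth near the forward integral curves of $\nabla\phi$ from the support of $p$, up to time $T$. Then for $t<T$, $EF$ is a pulse of order $\alpha-1$ with the same frequencies $\theta$. Its leading amplitude is the forward solution $r_0$ of
\[
-i\theta\big(2\lan\nabla\phi,\nabla r_0\ran-(\Box\phi)r_0\big)=p_0.
\]
\item Let $\psi(y,\theta)$ be real and smooth, with $\lan\nabla\psi,\nabla\psi\ran\neq0$ on the support of an amplitude $p$. There is an amplitude $r$, supported in the support of $p$, such that $r_0=p_0/\lan\nabla\psi,\nabla\psi\ran$ and $P(\la^{-2}e^{i\la\psi}r)-e^{i\la\psi}p$ is negligible, uniformly in $\theta$.
\end{enumerate}
\end{prop}

The next statement is the form we need of the emission of a wave from a submanifold of codimension three; compare \cite{GU,SaB}.

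\begin{prop}\label{emit}
Let $\Gamma=\{t'=0,\ z=0\}$, and write $y'=(t',z)$ for the component of $y$ in the normal space $N$. Let
\[
F=\la^\beta\int_Ne^{i\la\lan\zeta,y'\ran}p(y,\zeta,\la)\,d\zeta,
\]
where $p$ is a compactly supported amplitude and $\zeta$ stays close to a nonzero null vector $k\in N$. Consider a point of $\mathcal Q_\Gamma$ at which $\nabla\phi_\Gamma$ is parallel to $k$. Near it, $EF$ is a pulse of order $\beta-\frac52$ with phase $\phi_\Gamma$, and on $\mathcal Q_\Gamma$ its leading amplitude is
\[
c\,|\theta z|^{-1/2}\,p_0\big((0,0,y''),\ \theta\nabla\phi_\Gamma\big),
\]
with a constant $c\neq0$.
\end{prop}

These propositions are proved in the appendix.

\section{The Proof of Theorem \ref{main}}

We fix a cascade, with set of leaves $L$, and a point $y_*\in\gamma_o$ with $y_*\neq y_o$ and $t(y_*)<T$. Put $n=|L|=4^J$.

\subsection{The choice of frequencies}
Let $\Theta$ be the vector space of families of real numbers $(\theta_a)$, one for each node, such that
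\begin{equation}\label{cons}
\theta_an_a=\sum_{b\in\In(a)}\theta_bn_b\qquad\text{at every vertex }a.
\end{equation}
Put $k_a=\theta_an_a$, and $k_A=\sum_{l\in A}k_l$ for $A\subset L$. Then $k_{L(a)}=k_a$. We call $A$ a \emph{bundle} if it is a union of sets $L(b)$ for nodes $b$ with a common direction. By C3 these nodes belong to one generation.

At a vertex $a$, label the inputs $1,\dots,4$, and set $k_0=-k_a$ and $q_{ij}=2\lan k_i,k_j\ran$. Define
\[
\mathcal M_1(a)=\sum_{0\leq i<j\leq4}\frac1{q_{ij}},\qquad
\mathcal M_2(a)=\sum\frac1{q_{ij}\,q_{i'j'}}.
\]
The second sum runs over the fifteen ways of choosing two disjoint pairs in $\{0,\dots,4\}$.

\begin{lemma}\label{freq}
There is $(\theta_a)\in\Theta$, with $\theta_o=1$, such that:
\begin{enumerate}[(i)]
\item $k_A\neq0$ for every nonempty $A\subset L$;
\item $k_A$ is null only if $A$ is a bundle;
\item $\mathcal M_1(a)\neq0$ and $\mathcal M_2(a)\neq0$ at every vertex.
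\end{enumerate}
\end{lemma}

\begin{proof}
These are finitely many homogeneous algebraic conditions, so it suffices to show that none of them fails identically on $\Theta$. Since the inputs of $a$ span $N_a$, any solution of \eqref{cons} on the generations $\geq j$ extends to an element of $\Theta$.

For nonempty $A$, let $j=j(A)$ be the largest integer such that $A$ is a union of sets $L(b)$ of generation $j$. If $j=J$, then $k_A=\theta_on_o$. Suppose that $j<J$. For a vertex $a$ of generation $j+1$, put
\[
I_a=\{b\in\In(a):\ L(b)\subset A\}.
\]
Take $\theta_b=\kappa_b$ on $\In(a)$ and $\theta=0$ on all other nodes of generation $\geq j$. For this element of $\Theta$,
\begin{equation}\label{var}
k_A=\sum_{b\in I_a}\kappa_bn_b.
\end{equation}
If $|I_a|=2$, this vector is not null. If $|I_a|=1$, it is a nonzero multiple of the direction of the input in $I_a$. If $|I_a|=3$, it is a nonzero multiple of the direction of the missing input. By maximality of $j$, one of these cases occurs for some $a$. This proves that $k_A$ does not vanish identically.

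Suppose now that $\lan k_A,k_A\ran=0$ on all of $\Theta$. The range of the linear map $k_A$ is then a totally null subspace, hence a null line $\ell$. We have just seen that
\begin{equation}\label{gen}
\ell\text{ is the direction of a node of generation }j(A).
\end{equation}
If $j=J$, then $A$ is a bundle. Otherwise \eqref{var} shows that each $I_a$ is empty, or is all of $\In(a)$, or consists of one input with direction $\ell$, or omits only one input, with direction $\ell$.

Let $A'$ be the union of the $L(a)$ with $|I_a|\geq3$. By \eqref{cons}, $k_{A'}-k_A$ takes values in $\ell$, and therefore so does $k_{A'}$. If $A'$ were nonempty, then $j(A')>j(A)$, and \eqref{gen} for $A$ and for $A'$ would contradict C3. So $A'$ is empty and $A$ is a bundle.

For (iii), the solutions of \eqref{cons} at the single vertex $a$ form a plane. The restriction of $\Theta$ to this plane is onto, since its range contains $(\theta_a,\theta_b)=(0,\kappa_b)$ and a point with $\theta_a\neq0$. As $(\theta_a,\theta_b)\to(0,\kappa_b)$, only the four numbers $q_{0b}=-2\theta_a\theta_b\lan n_a,n_b\ran$ tend to zero. In the limit $k_1+\dots+k_4=0$, so complementary pairs in $\{1,\dots,4\}$ have the same $q$, and $q_{12}+q_{13}+q_{14}=0$. It follows that
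\[
\theta_a\mathcal M_1(a)\to-\frac{\sigma_a}2,\qquad
\theta_a\mathcal M_2(a)\to-\frac{\sigma_a}2\Big(\frac1{q_{12}}+\frac1{q_{13}}+\frac1{q_{14}}\Big)
=\frac{\sigma_a\,(q_{12}^2+q_{13}^2+q_{14}^2)}{4\,q_{12}q_{13}q_{14}}.
\]
Both limits are nonzero by C4.
\end{proof}

We fix these frequencies from now on.

\subsection{The location of the interactions}
We define closed sets $K_A\subset\mr^{1+d}$ by induction on $|A|$. For a leaf, $K_{\{l\}}=\gamma_l$. For $|A|\geq2$, let
\[
R_A=\bigcup_\pi\ \bigcap_{B\in\pi}K_B,
\]
with $\pi$ as in \eqref{hier}. If $k_A$ is not null, put $K_A=R_A$. If $k_A$ is null, let $K_A$ be the union of the forward rays parallel to $k_A$ that start in $R_A$.

\begin{lemma}\label{causal}
Suppose that $L(b)$ is partitioned into at least two sets $L(c)$, and that all the corresponding rays $\gamma_c$ contain a point $y$. Then $y=y_b$, and the nodes $c$ are the four inputs of $b$.
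\end{lemma}

\begin{proof}
Choose $c$ of the lowest generation in the partition, and let $a$ be the vertex of which it is an input. Any two sets of the form $L(\cdot)$ are nested or disjoint, so the other inputs of $a$ also belong to the partition. Their rays meet only at $y_a$, and hence $y=y_a$.

Suppose that $a\neq b$. Then $a$ is an input of a vertex $a'$ with $L(a')\subset L(b)$. Let $a''$ be another input of $a'$. Either $a''$ belongs to the partition, or its four inputs do, in which case $y=y_{a''}$. In both cases $y\in\gamma_{a''}$. Thus $\gamma_a$ and $\gamma_{a''}$ share the distinct points $y_a$ and $y_{a'}$, although their directions differ. This is a contradiction.
\end{proof}

\begin{lemma}\label{locate}
If $y\in K_A$, then $A$ can be partitioned into sets $L(c)$ with $y\in\gamma_c$ for every $c$.
\end{lemma}

\begin{proof}
We use induction on $|A|$. For $y\in R_A$, combine the partitions of the sets $B\in\pi$. This settles the case in which $k_A$ is not null.

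If $k_A$ is null, then $A=\bigcup L(b_i)$, with all $n_{b_i}$ parallel to $k_A$, by Lemma \ref{freq}. Let $y\in R_A$, and take the partition just found. None of its sets can strictly contain an $L(b_i)$, for then $A$ would contain the leaves of a sibling of $b_i$, and that sibling has another direction. So the partition refines $\{L(b_i)\}$. By Lemma \ref{causal}, $y\in\gamma_{b_i}$ for every $i$. This remains true when $y$ moves forward parallel to $k_A$.
\end{proof}

The two lemmas have the following consequences for a vertex $a$, which make up Claim 1.
\begin{enumerate}[(a)]
\item $R_{L(a)}\subset\{y_a\}$.
\item Let $A$ be a union of at least two of the sets $L(b)$, $b\in\In(a)$. If $\pi$ is a partition of $A$ and $y_a\in\bigcap_{B\in\pi}K_B$, then every $B\in\pi$ is a union of sets $L(b)$, $b\in\In(a)$.
\end{enumerate}
For (b), refine $\pi$ by Lemma \ref{locate}, add the inputs of $a$ that are not in $A$, and apply Lemma \ref{causal}.

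\subsection{The symbol of the last wave}\label{symbol}
Let $\mathcal O\subset\mr$ be the open set of points near which one of the following holds:
\[
\text{I. } f^{(4)}\neq0;\qquad \text{II. } f^{(4)}\equiv0,\ f''f'''\neq0;\qquad \text{III. } f'''\equiv0,\ f''\neq0.
\]
It is dense, by \eqref{hyp}. Let $u_0$ be a solution with $C_0^\infty$ data $v_0\in\mathcal U_T$, such that
\begin{equation}\label{good}
u_0(y_a)\in\mathcal O\qquad\text{for every vertex }a.
\end{equation}

Choose $\delta>0$ so small that $u_0$ and the leaf rays are defined for $t\geq-2\delta$, all vertices lie in $\{t>\delta\}$, and distinct leaf rays are disjoint in $\{|t|\leq\delta\}$. Let $t(y_*)<T'<T$, and let $\mathcal Y\in C_0^\infty((-\delta,T))$ equal $1$ on $[0,T']$. We use Section \ref{spaces} with $V=\mathcal Y(t)f'(u_0)$.

For a leaf $l$, let $F_{\{l\}}$ be given by \eqref{pulse}, with order $1$ and phase $\phi_l$. We take an amplitude $p_0\geq0$ that is positive at $(\gamma_l\cap\{t=-\delta/2\},\theta_l)$ and is supported within a small distance $\eps$ of this point. Define
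\begin{equation}\label{defu}
u_A=EF_A,\qquad F_A=-\mathcal Y\sum_\pi f^{(|\pi|)}(u_0)\prod_{B\in\pi}u_B\quad\text{for }|A|\geq2.
\end{equation}
For $0\leq t\leq T'$, the $u_{\{l\}}$ solve the linearized equation and the other $u_A$ solve \eqref{hier}.

We now apply Proposition \ref{wf} inductively, using $k_A\neq0$. It shows that for $t\leq T$,
\begin{equation}\label{loc}
\WF_\la(u_A)\text{ lies in a neighborhood of }K_A\times\{k_A\}\text{ that shrinks to it as }\eps\to0.
\end{equation}
In the same sense, a product $\prod_{B\in\pi}u_B$ is negligible away from $\bigcap_{B\in\pi}K_B$. Below, $\eps$ is fixed small enough, and then $\la\to\infty$.

Call a pulse with phase $\phi_a$ \emph{positive} if the restriction of its leading amplitude to $\{\phi_a=0\}$ is a nonzero constant times a nonnegative function, and this function is positive at $(y,\theta_a)$ for $y\in\gamma_a$.

\begin{prop}\label{lower}
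Let $a$ be a node of generation $j$, and let $y\in\gamma_a$ be a point with $0<t(y)<T'$ other than the initial point. If $\eps$ is small, then near $y$ the family $u_{L(a)}$ is a positive pulse of order at least $-\frac{13}6(4^j-1)$. Its frequencies $\theta$ lie in an interval that shrinks to $\theta_a$ as $\eps\to0$. In particular, for some $c>0$ and all large $\la$,
\begin{equation}\label{lowerbd}
|u_L(y_*)|\geq c\la^{-3n}.
\end{equation}
\end{prop}

\begin{proof}
For a leaf, the assertion follows from the transport equation in Proposition \ref{wkb}, and the order is $0$.

Let $a$ be a vertex whose inputs $1,\dots,4$ satisfy the assertion at $y_a$, with orders $\nu_i$ and leading amplitudes $p_0^i$. For $I\subset\{1,\dots,4\}$, write $u_I$ for the term associated with $\bigcup_{i\in I}L(i)$. By (b) and \eqref{loc}, near $y_a$ the source of $u_I$ contains only products of terms $u_{I'}$ with $I'\subsetneq I$, up to a negligible error.

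If $|I|=2$ or $3$, the frequency of $u_I$ is not null, by Lemma \ref{freq}. The second parts of Propositions \ref{wf} and \ref{wkb} then determine $u_I$ near $y_a$. It is an integral of $\exp(i\la\sum_{i\in I}\tau_i\phi_i)$ over $\tau_i$ near $\theta_i$, and its amplitude is, to leading order, that of its source divided by
\[
\la^2\Big\lan\sum_{i\in I}\tau_i\nabla\phi_i,\ \sum_{i\in I}\tau_i\nabla\phi_i\Big\ran.
\]
At $(y,\tau)=(y_a,\theta)$, this divisor is $\la^2q_{ij}$ for $I=\{i,j\}$, and $\la^2q_{0m}$ for the triple that omits $m$.

Put $f_j=f^{(j)}(u_0(y_a))$. The pair $\{i,j\}$ contributes the factor $-\la^{-2}f_2/q_{ij}$. The triple that omits $m$ contributes the factor
\[
-\frac{\la^{-2}}{q_{0m}}\Big(f_3-\la^{-2}f_2^2\sum_{\substack{1\leq i<j\leq4\\ i,j\neq m}}\frac1{q_{ij}}\Big),
\]
where we keep the leading part of each term. Substituting in \eqref{defu}, we find near $y_a$
\begin{equation}\label{source}
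F_{L(a)}=\la^{\nu_1+\dots+\nu_4-\mu}\int_{\mr^4}e^{i\la\sum\tau_i\phi_i(y)}\Big(g(y,\tau)\prod_{i=1}^4p_0^i(y,\tau_i)+O(\la^{-1})\Big)d\tau.
\end{equation}
Here $g$ is real and smooth. According to the case that holds at $u_0(y_a)$,
\[
\big(\mu,\ g(y_a,\theta)\big)=
\begin{cases}
(0,\ -f_4)&\text{in case I},\\
(2,\ f_2f_3\,\mathcal M_1(a))&\text{in case II},\\
(4,\ -f_2^3\,\mathcal M_2(a))&\text{in case III}.
\end{cases}
\]
In cases II and III the terms of higher order in $\la$ vanish identically near $y_a$, so their lower order corrections are absent too. By Lemma \ref{freq}, $g(y_a,\theta)\neq0$.

By (a), $F_{L(a)}$ is negligible outside a neighborhood of $y_a$ that shrinks with $\eps$. We may therefore insert a nonnegative cutoff in \eqref{source} and assume that $g$ has one sign on the support.

Since $\phi_i$ vanishes on $\Gamma_a$, we can write $\phi_i=\lan e_i(y),y'\ran$, where $y'$ is the component of $y-y_a$ in $N_a$, and $e_i(y)\in N_a$ is smooth with $e_i(y_a)=n_i$. The linear map
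\[
\tau\mapsto\zeta=\sum_i\tau_ie_i(y)
\]
is onto $N_a$, and at $y_a$ it sends $\theta$ to $k_a$. Integrating along its fibers puts \eqref{source} in the form of Proposition \ref{emit}.

For $y\in\Gamma_a$ all four phases vanish, so the leading integrand is a nonzero constant times a nonnegative function, positive at $(y_a,\theta)$. Its fiber integral has the same property at $(y_a,k_a)$. Proposition \ref{emit} now shows that $u_{L(a)}$ is a positive pulse of order
\[
\sum\nu_i-\mu-\tfrac52\ \geq\ \sum\nu_i-\tfrac{13}2.
\]
This completes the induction. Finally $\phi_o(y_*)=0$, so the integral \eqref{pulse} for $u_L(y_*)$ does not oscillate, and \eqref{lowerbd} follows from positivity.
\end{proof}

\begin{lemma}\label{data}
The Cauchy data $v_A=(u_A,\p_tu_A)|_{t=0}$ are those of a family in the complexification of $\mathcal D$, and $\la^{-s}v_A$ is bounded there.
\end{lemma}

\begin{proof}
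The $v_A$ are supported in a fixed compact set. If the leaves in $A$ do not all have the same ray, then $K_A$ does not meet $\{|t|\leq\delta\}$, by Lemma \ref{locate}. In that case $v_A$ is negligible.

Otherwise the leaves have a common phase $\phi$, by C1. A product of pulses with phase $\phi$ is again a pulse, with the frequencies added, provided their sum stays away from zero. This is so because $k_B\neq0$ for all nonempty $B\subset A$. By induction and Proposition \ref{wkb}, $u_A$ is a pulse of order at most $0$ for $t<\delta$.

Thus, up to a negligible error, $u_A=U_\la(y,\la\phi(y))$, where $U_\la$ is bounded in the space of smooth functions that are Schwartz in the last variable. The data of such a family are $O(\la^s)$ in $\mathcal H^s$. On their support $\{\phi=t=0\}$ is one of the $S_i$. A vector field $Z$ tangent to $S_i$ satisfies $Z\phi=h\phi$ with $h$ smooth, so it preserves this form. Hence every seminorm of $I\mathcal H^s(S_i)$ is $O(\la^s)$.
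\end{proof}

\subsection{The passage to the nonlinear solution}
Let $\vphi\in C_0^\infty((0,T)\times\mr^d)$ equal $1$ near $y_*$, and let $\chi\in C_0^\infty(\mr^{1+d}\setminus0)$ equal $1$ near $n_o$. The operators $Q_\la=\chi(D/\la)\vphi$ are uniformly bounded on $L^\infty$. Write $u(v)$ for the solution with data $v$. Put $N=(s+4)n(n+1)$, and consider the closed subsets of $\mathcal U_T$
\[
\mathcal E_m=\{v\in\mathcal U_T:\ \|Q_\la u(v)\|_{L^\infty}\leq m\la^{-N}\text{ for all }\la\geq1\},\qquad m\in\mathbb N.
\]

\begin{prop}\label{baire}
Each $\mathcal E_m$ has empty interior.
\end{prop}

\begin{proof}
Suppose not. By density, the interior contains $C_0^\infty$ data $v_0$. We may arrange that $u_0=u(v_0)$ satisfies \eqref{good}. Indeed, given a vertex $a$, solve the linearized equation backwards from $C_0^\infty$ data at time $t(y_a)$ with value $1$ at $y_a$. This gives a $C_0^\infty$ perturbation of $v_0$ along which $u(v)(y_a)$ has nonzero derivative. Since $\mathcal O$ is open and dense, we can treat the vertices one at a time.

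Let $w_1,\dots,w_j$ range over a bounded subset of $\mathcal D$. There is $h_0>0$ such that all the points $v_0+h\sum_{i\in I}w_i$, with $0<h\leq h_0$, belong to $\mathcal E_m$. By smoothness of the solution map,
\[
D^ju(v_0)(w_1,\dots,w_j)=h^{-j}\sum_{I\subset\{1,\dots,j\}}(-1)^{j-|I|}\,u\Big(v_0+h\sum_{i\in I}w_i\Big)+O(h)
\]
in $L^\infty$. Applying $Q_\la$ and taking $h=h_0\la^{-N/(j+1)}$ gives
\begin{equation}\label{deriv}
\|Q_\la D^ju(v_0)(w_1,\dots,w_j)\|_{L^\infty}\leq C\la^{-N/(j+1)}.
\end{equation}
The bound persists when we extend $D^ju(v_0)$ to complex data by multilinearity.

Construct the $u_A$ as in Section \ref{symbol}, with $T'$ so large that $\vphi$ is supported in $\{t<T'\}$. For $0\leq t\leq T'$ we have
\begin{equation}\label{faa}
u_A=\sum_{\pi}D^{|\pi|}u(v_0)\big((v_B)_{B\in\pi}\big),
\end{equation}
where now $\pi$ runs over all partitions of $A$. To see this, suppose first that the $v_B$ are real. The right side is then the mixed derivative in the variables $\epsilon_l$, $l\in A$, at $\epsilon=0$, of
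\[
u\Big(v_0+\sum_{\emptyset\neq B\subset L}v_B\prod_{l\in B}\epsilon_l\Big).
\]
These derivatives solve \eqref{hier} with data $v_A$. This identity is polynomial in the $v_B$, so it holds for complex $v_B$ as well, and \eqref{faa} follows by uniqueness.

Lemma \ref{data}, \eqref{deriv} and \eqref{faa} give
\[
\|Q_\la u_L\|_{L^\infty}\leq C\la^{sn-N/(n+1)}=C\la^{-4n}.
\]
On the other hand $k_L=n_o$, so for small $\eps$ the difference $Q_\la u_L-\vphi u_L$ is negligible, by \eqref{loc}. This contradicts \eqref{lowerbd}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Take a sequence of pairs $(\vphi,\chi)$ as above whose supports shrink to $y_*$ and $n_o$. If $(y_*,n_o)\notin\WF(u(v))$, then $\|Q_\la u(v)\|_{L^\infty}=O(\la^{-\infty})$ for one of these pairs, so $v$ belongs to one of the corresponding sets $\mathcal E_m$. By Proposition \ref{baire}, such $v$ form a meagre set.

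The pairs $(y_*,n_o)$ obtained from all cascades form a subset of a separable metric space. Choose a countable dense subset of it, and discard the corresponding meagre sets of data. Since $\WF(u)$ is closed, the remaining data have the stated property.
\end{proof}

\section{Appendix: The Proofs of Propositions \ref{wf}, \ref{wkb} and \ref{emit}}

For a real phase $\psi$,
\begin{equation}\label{conj}
e^{-i\la\psi}P(e^{i\la\psi}r)=\la^2\lan\nabla\psi,\nabla\psi\ran r-i\la\big(2\lan\nabla\psi,\nabla r\ran-(\Box\psi)r\big)+Pr.
\end{equation}
By energy estimates, $E$ maps negligible families with fixed compact support to negligible families.

\begin{proof}[Proof of Proposition \ref{wkb}]
In the first part take $\psi=\theta\phi$, so that the first term of \eqref{conj} vanishes. Solve the successive transport equations forward along $\nabla\phi$. In the second part, divide successively by $\lan\nabla\psi,\nabla\psi\ran$. In both cases Borel summation leaves a negligible error.
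\end{proof}

The same construction applies to the Cauchy problem with data $(0,e^{i\la\xi\cdot x}g(x))$ at time $r$, where $\xi\neq0$. With Duhamel's formula it gives, for $p\in C_0^\infty$ and $k=(\tau,\xi)$, and up to a negligible error,
\begin{equation}\label{duh}
E\big(e^{i\la\lan k,y\ran}p\big)=\frac1\la\sum_\pm\int_{-\infty}^te^{i\la(\xi\cdot x-\tau r\mp(t-r)|\xi|)}\,b_\pm(r,t,x,\la)\,dr,
\end{equation}
where
\[
b_\pm=\frac{\pm i}{2|\xi|}\,p\Big(r,\ x\mp(t-r)\frac\xi{|\xi|}\Big)+O(\la^{-1})\quad\text{in }C^\infty.
\]
The amplitudes $b_\pm$ vanish unless the point at which $p$ is evaluated lies in its support. Everything depends smoothly on $k$ and on any further parameters.

\begin{proof}[Proof of Proposition \ref{wf}]
The first part follows from the convolution formula for the Fourier transform of a product. The second is semiclassical elliptic regularity; see \cite{Zw2}.

For the third, use partitions of unity in $y$ and $k$ and the Fourier inversion formula. Up to a negligible error, they write $F$ as a finite sum of integrals in $k$, with polynomially bounded coefficients, of functions $e^{i\la\lan k,y\ran}p(y)$. In each integral, $(y,k)$ ranges over an arbitrarily small neighborhood of a point of $\WF_\la(F)$.

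If $k$ stays away from the null cone, the second part of Proposition \ref{wkb} gives a solution with the same phase and support. If $k$ is close to the null cone, use \eqref{duh} and substitute $r=t-\sigma$. Each term becomes $e^{i\la\lan k,y\ran}$ times
\[
\frac1\la\int_0^\infty e^{i\la\sigma(\tau\mp|\xi|)}\,b_\pm(t-\sigma,t,x,\la)\,d\sigma.
\]
All the $y$ derivatives of this factor are locally bounded, so the frequency is still $k$. For the sign with $\tau\mp|\xi|$ small, the factor is supported on the forward rays from the support of $p$ with direction $(1,\pm\xi/|\xi|)$, which is nearly parallel to $k$. For the other sign, integration by parts shows that it is negligible off the support of $p$. Refining the partitions proves the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{emit}]
Work in the Lorentz coordinates adapted to $\Gamma$, and write $t$ for $t'$. Since $F$ is negligible off $\Gamma$, we may cut it off so that its support lies before the point under consideration.

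Apply \eqref{duh} with spatial frequency $(\xi,0)$, $\xi\in\mr^2$, and integrate in $\zeta=(\tau,\xi)$. In the variables $(r,\tau)$ the phase has the single nondegenerate critical point $r=0$, $\tau=\pm|\xi|$, and only one sign meets the support of $p$. Stationary phase \cite[Section 7.7]{Hor} contributes a factor $2\pi/\la$.

Write the remaining null frequency as $\zeta=\theta(1,\omega)$ with $|\omega|=1$, so that $d\xi=|\theta|\,d\theta\,d\omega$. We obtain, with a constant $c'\neq0$,
\[
EF=c'\la^{\beta-2}\iint e^{i\la\theta(\omega\cdot z-t)}\Big(p_0\big((0,z-t\omega,y''),\theta(1,\omega)\big)+O(\la^{-1})\Big)d\omega\,d\theta.
\]
The only critical point in $\omega$ that meets the support is $\omega=z/|z|$. There the phase equals $\theta\phi_\Gamma$, and its second derivative is $-\theta|z|$. Stationary phase contributes a nonzero constant times $|\la\theta z|^{-1/2}$. On $\mathcal Q_\Gamma$ we have $z-t\omega=0$ and $(1,\omega,0)=\nabla\phi_\Gamma$, which gives the stated amplitude.
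\end{proof}

\begin{thebibliography}{99}
\bibitem{Beals1} M. Beals, \emph{Self-spreading and strength of singularities for solutions to semilinear wave equations}, Ann. of Math. 118 (1983).
\bibitem{Beals2} M. Beals, \emph{Singularities of conormal radially smooth solutions to nonlinear wave equations}, Comm. Partial Differential Equations 13 (1988).
\bibitem{Bony1} J.-M. Bony, \emph{Interaction des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, S\'eminaire Goulaouic--Meyer--Schwartz, 1981--82.
\bibitem{Bony2} J.-M. Bony, \emph{Second microlocalization and propagation of singularities for semi-linear hyperbolic equations}, in Hyperbolic Equations and Related Topics, Academic Press, 1986.
\bibitem{Bony3} J.-M. Bony, \emph{Singularit\'es des solutions de probl\`emes de Cauchy hyperboliques non lin\'eaires}, in Advances in Microlocal Analysis, Reidel, 1986.
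\bibitem{CLZ} X. Chen, S. Lu and R. Zhang, \emph{Unique inversion of smooth nonlinearity in semilinear wave equations on Lorentzian manifolds}, arXiv:2607.17501.
\bibitem{GU} A. Greenleaf and G. Uhlmann, \emph{Recovering singularities of a potential from singularities of scattering data}, Comm. Math. Phys. 157 (1993).
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{JS} M. Joshi and A. S\'a Barreto, \emph{The generation of semilinear singularities by a swallowtail caustic}, Amer. J. Math. 120 (1998).
\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).
\bibitem{LLPT} M. Lassas, T. Liimatainen, L. Potenciano-Machado and T. Tyni, \emph{Uniqueness, reconstruction and stability for an inverse problem of a semi-linear wave equation}, J. Differential Equations 337 (2022).
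\bibitem{LUW} M. Lassas, G. Uhlmann and Y. Wang, \emph{Inverse problems for semilinear wave equations on Lorentzian manifolds}, Comm. Math. Phys. 360 (2018).
\bibitem{Leb1} G. Lebeau, \emph{\'Equations des ondes semi-lin\'eaires II. Contr\^ole des singularit\'es et caustiques non lin\'eaires}, Invent. Math. 95 (1989).
\bibitem{Leb2} G. Lebeau, \emph{Singularit\'es des solutions d'\'equations d'ondes semi-lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
\bibitem{MR1} R. Melrose and N. Ritter, \emph{Interaction of nonlinear progressing waves for semilinear wave equations}, Ann. of Math. 121 (1985).
\bibitem{MR2} R. Melrose and N. Ritter, \emph{Interaction of progressing waves for semilinear wave equations II}, Ark. Mat. 25 (1987).
\bibitem{RR1} J. Rauch and M. Reed, \emph{Jump discontinuities of semilinear, strictly hyperbolic systems in two variables: creation and propagation}, Comm. Math. Phys. 81 (1981).
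\bibitem{RR2} J. Rauch and M. Reed, \emph{Singularities produced by the nonlinear interaction of three progressing waves; examples}, Comm. Partial Differential Equations 7 (1982).
\bibitem{SaB} A. S\'a Barreto, \emph{Interactions of semilinear progressing waves in two or more space dimensions}, Inverse Probl. Imaging 14 (2020).
\bibitem{SM} A. S\'a Barreto and R. Melrose, \emph{Examples of non-discreteness for the interaction geometry of semilinear progressing waves in two space dimensions}, Lecture Notes in Math. 1324, Springer, 1988.
\bibitem{SW} A. S\'a Barreto and Y. Wang, \emph{Singularities generated by the triple interaction of semilinear conormal waves}, Anal. PDE 14 (2021).
\bibitem{Wei} S. Weinberg, \emph{Infrared photons and gravitons}, Phys. Rev. 140 (1965).
\bibitem{Zw1} M. Zworski, \emph{An example of new singularities in the semi-linear interaction of a cusp and a plane}, Comm. Partial Differential Equations 19 (1994).
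\bibitem{Zw2} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
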